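# The bulk Hilbert space of double scaled SYK is complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin's bulk-to-boundary map realizes every chord state as a state of two copies of the SYK model. We prove a converse. For almost every choice of couplings, the operator norm of any polynomial in the left and right Hamiltonians, the matter operators and continuous functions of the wormhole length, taken over all $2^N$ microscopic states, converges to its bulk value. Every microscopic state, however atypical, therefore has the correlation functions of a mixture of chord states. It is enough to allow one extra matter chord of arbitrary weight. In particular, SYK operators converge strongly to mixed $\mathfrak q$-Gaussians at every $\lambda>0$, and the ground state energy of the Maldacena–Qi model is that of the empty wormhole. The proof shows that the chord algebra holds in norm at finite $N$ for chord numbers up to any power of $N$, and that the Fock representation of the $\mathfrak q$-commutation relations is faithful for all $|\mathfrak q|<1$.

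## 1 Introduction

A holographic dictionary for states makes two claims. Every bulk state is realized on the boundary, and every boundary state is described by the bulk. In terms of observables $Z$, these read

$$\|Z\|_{\rm boundary}\ \ge\ \|Z\|_{\rm bulk},\tag{1}$$

$$\|Z\|_{\rm boundary}\ \le\ \|Z\|_{\rm bulk}.\tag{2}$$

For double scaled SYK, Lin [1] built a bulk Hilbert space from the chord diagrams of [2] and mapped it to the boundary, with the chord number going to the operator size. This is claim (1). It rests on the convergence of moments, proved in [3, 4, 5]. Later work found the algebra of the two-sided chord operators [6], showed that the one-sided algebra is a Type II$_1$ factor [7], and followed the size of the thermofield double in a single sample for a time growing with $N$ [8].

Moments of fixed order cannot give (2). They do not notice an exponentially small fraction of the states, and the ground state of a perturbed Hamiltonian could lie in that fraction. Even the case $Z=H$ was settled only recently, by He [9], following the result of Basu, Kothari and Midha [10] for $1\ll q\ll\sqrt N$ (see also [11]).

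For all polynomials in one-sided operators, (1) and (2) amount to *strong convergence* to a $\mathfrak q$-Gaussian family. Matrix models with this property were constructed by Caspers and Chen [12] for $|\mathfrak q|<\sqrt2-1$, and by Davis [13] for all $|\mathfrak q|<1$ and for mixed families. Those models were designed for the purpose. To our knowledge the question has remained open for SYK itself, as has its two-sided version.

In this paper we prove (2) for the two-sided algebra of [1], including the length. The precise statement is Theorem 1.

In Section 2 we show that the chord algebra holds in norm at finite $N$. We use the twisted oscillators of [10], together with a new exclusion principle proved in Appendix A. In Section 3 we show that no representation of the chord algebra has larger norms than the bulk ones. Passing from approximate relations to an exact representation is the strategy of [12]. Their range of $\mathfrak q$ is the range in which the Fock representation was known to be faithful [14], and we remove this restriction. In Section 4 we return to fixed couplings and draw the consequences.

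### 1.1 Conventions

Let $N$ be even and $\{\psi_i,\psi_j\}=2\delta_{ij}$. For $S\subset\{1,\dots,N\}$, let $\Psi_S$ be the product of the fermions in $S$, with a phase that makes it Hermitian. Fix finitely many species $a=0,\dots,d$ with even sizes $q_a$, and set

$$X_a=u_a\sum_{|I|=q_a}J_{a,I}\Psi_I,\qquad u_a=\binom N{q_a}^{-1/2}.$$

The $J_{a,I}$ are independent standard Gaussians. The Hamiltonian is $H=X_0$, with $q=q_0$, and the other $X_a$ are matter operators. The double scaling limit is

$$2q^2/N\to\lambda\in(0,\infty),\qquad q_a/q\to\Delta_a\in(0,\infty),\qquad \mathfrak q_{ab}=e^{-\lambda\Delta_a\Delta_b}.$$

The two-sided Hilbert space $\mathcal H^{(N)}$ has the $2^N$ operators $\Psi_S$ as an orthonormal basis. The maximally entangled state is $\Omega=\Psi_\emptyset$. A superscript $\sigma=\mathsf L,\mathsf R$ denotes left or right multiplication. The size and the length are

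$$\mathsf s\,\Psi_S=|S|\,\Psi_S,\qquad \ell=\frac{2q}{N}\min(\mathsf s,N-\mathsf s).$$

For $\mathsf s\le N/2$ this is the length of [1]. We fold it because multiplication by the fermion parity commutes with every $X_a^\sigma$ and sends $\mathsf s$ to $N-\mathsf s$.

An *observable* is a noncommutative polynomial, independent of $N$, in the $X_a^\sigma$ and in functions $F(\ell)$ with $F$ continuous on $[0,\infty]$. Constants $C$ are independent of $N$ and may change from line to line. All estimates are for large $N$.

## 2 Chords at finite $N$

### 2.1 Review of the chord Hilbert space

The chord Hilbert space $\mathcal F=\bigoplus_m\mathcal F_m$ is spanned by words $|w\rangle=|w_1\cdots w_m\rangle$ in the species labels. Chords are created and annihilated on the left by

$$\alpha_a^{\mathsf L\dagger}|w\rangle=|aw\rangle,\qquad \alpha^{\mathsf L}_a|w\rangle=\sum_i\delta_{aw_i}\prod_{j<i}\mathfrak q_{aw_j}\;|w\text{ without }w_i\rangle ,$$

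and on the right by the mirror images. The inner product is fixed by making these operators adjoint and giving the empty word norm 1.

We use the following facts, valid for any real symmetric $\mathfrak q_{ab}$ with $\mathfrak q_*=\max|\mathfrak q_{ab}|<1$. The inner product is positive definite and the $\alpha_a^\sigma$ are bounded [15]. Words with different letter content are orthogonal, and reversal of words is unitary. The Gram matrices $\Gamma_m$ of the words obey $\Gamma_m\ge\omega\,(1\otimes \Gamma_{m-1})$ with $\omega>0$ independent of $m$ [16]. Equivalently,

$$\sum_a\alpha_a^{\sigma\dagger}\alpha_a^\sigma\ge\omega\quad\text{on }\mathcal F_m,\ m\ge1.\tag{3}$$

For $0<\Delta\le\infty$, add a letter $*$ of weight $\Delta$, so that $\mathfrak q_{a*}=e^{-\lambda\Delta_a\Delta}$. Let $\mathcal H_\Delta$ be spanned by the words with exactly one $*$. For finite $\Delta$ this is a sector of Lin's Hilbert space, containing one particle that our observables neither create nor destroy. Nothing can cross a chord of infinite weight, so $\mathcal H_\infty\cong\mathcal F\otimes\mathcal F$. We set $\mathcal H_0=\mathcal F$, where $|*\rangle$ means the empty word.

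On $\mathcal H_\Delta$, the length $\ell$ is $\lambda$ times the total weight of the word, and $X_a^\sigma=\alpha_a^\sigma+\alpha_a^{\sigma\dagger}$. The operators $A_a^\sigma=\alpha_a^\sigma$ satisfy the *chord algebra* [6, 7]:

$$A_a^\sigma A_b^{\sigma\dagger}=\delta_{ab}+\mathfrak q_{ab}A_b^{\sigma\dagger}A_a^\sigma,\tag{4}$$

$$[A_a^{\mathsf L},A_b^{\mathsf R}]=0,\qquad [A_a^{\mathsf L},A_b^{\mathsf R\dagger}]=\delta_{ab}\,e^{-\Delta_a\ell},\tag{5}$$

$$F(\ell)A_a^{\sigma\dagger}=A_a^{\sigma\dagger}F(\ell+\lambda\Delta_a).\tag{6}$$

Write $\|Z\|_\Delta$ for the norm on $\mathcal H_\Delta$, and define

$$\|Z\|_{\rm bulk}=\sup_{0\le\Delta\le\infty}\|Z\|_\Delta .$$

This is finite, since (4) gives $\|A_a^\sigma\|^2\le(1-\mathfrak q_{aa})^{-1}$.

**Theorem 1.** *Almost surely, for every observable $Z$,*

$$\lim_{N\to\infty}\|Z\|_{\mathcal H^{(N)}}=\|Z\|_{\rm bulk}.$$

*Moreover, for fixed $Z$ and $\varepsilon,K>0$, the probability that $\|Z\|_{\mathcal H^{(N)}}>\|Z\|_{\rm bulk}+\varepsilon$ is at most $e^{-N^K}$ for large $N$.*

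The extra chord cannot be omitted. If $F\neq0$ is supported in $(0,\lambda\min_a\Delta_a)$, then $F(\ell)$ vanishes on $\mathcal F$, while its microscopic norm tends to $\max|F|$.

### 2.2 The microscopic chord algebra

Let $\mathcal G$ be the space of $\mathcal H^{(N)}$-valued polynomials in the couplings, with $\|\xi\|^2=\mathbb E\|\xi(J)\|^2$. The adjoint of $\partial_{a,I}=\partial/\partial J_{a,I}$ is $J_{a,I}-\partial_{a,I}$. As in [9, 10], define

$$b^\sigma_{a,I}=\Psi_I^\sigma\,\partial_{a,I},\qquad A_a^\sigma=u_a\sum_Ib^\sigma_{a,I}.$$

Then $X_a^\sigma=A_a^\sigma+A_a^{\sigma\dagger}$ exactly, and the Hermite degree plays the role of the chord number. On a given side,

$$b_{a,I}b_{b,I'}=(-1)^{|I\cap I'|}b_{b,I'}b_{a,I},\qquad b_{a,I}b_{b,I'}^\dagger=\delta_{ab}\delta_{II'}+(-1)^{|I\cap I'|}b_{b,I'}^\dagger b_{a,I}.\tag{7}$$

**Proposition 2.** *Fix $K$. On polynomials of degree at most $N^K$, the operators $A_a^\sigma$ and $A_a^{\sigma\dagger}$ have norm at most $C$, and each of (4), (5), (6) holds up to an error whose norm tends to zero.*

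The difficulty is in (4). Replacing the sign in (7) by its average leaves a remainder whose obvious bound at degree $n$ is of order $n/\sqrt N$, and we will need $n\gg N$. He [9] controls the main positive part of this remainder, which is what a bound on $\|H\|$ requires. We need all of it to be small.

Put $p_a=q_a/N$. For $U\subset\{1,\dots,N\}$ define

$$\chi^a_U(I)=\prod_{i\in U}\frac{1_I(i)-p_a}{\sqrt{p_a(1-p_a)}},\qquad B_{a,U}=u_a\sum_I\chi^a_U(I)\,b_{a,I},$$

so that $B_{a,\emptyset}=A_a$. The next lemma says that few chords fit into the modes with small $|U|$, even when the total number of chords is a large power of $N$.

**Lemma 3.** *Fix $K$ and $0<\delta<1/4$. For all $k\ge0$ and all $\xi$ of degree at most $N^K$,*

$$\sum_{|U|=k}\|B_{a,U}\xi\|^2\le C\,N^{1/4+k\delta}\|\xi\|^2,$$

*with $C$ independent of $k$.*

The proof is in Appendix A. We now deduce Proposition 2.

*Proof of (4) and of boundedness.* Write $p=p_a$, $p'=p_b$ and $\bar p=1-p$. For $x,y\in\{0,1\}$ let $g_{xy}=1+\kappa(x-p)(y-p')$. The condition $g_{00}g_{11}=-g_{01}g_{10}$ reads

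$$2+\kappa(1-2p)(1-2p')+2\kappa^2p\bar pp'\bar p'=0,$$

and has a root $\kappa=-2+O(N^{-1/2})$. With this root, for $|I|=q_a$ and $|I'|=q_b$,

$$\prod_{i=1}^Ng_{1_I(i),1_{I'}(i)}=\frac{(-1)^{|I\cap I'|}}{c_N},\qquad \frac1{c_N}=g_{00}^{N-q_a-q_b}g_{10}^{q_a}g_{01}^{q_b}=e^{2q_aq_b/N+O(N^{-1/2})}.$$

In particular $c_N\to\mathfrak q_{ab}$. Expanding the product and inserting it in (7) gives the exact identity

$$A_aA_b^\dagger=\delta_{ab}+c_N\sum_U\tilde\kappa^{|U|}B_{b,U}^\dagger B_{a,U},\qquad\tilde\kappa=\kappa\sqrt{p\bar pp'\bar p'}=O(N^{-1/2}).$$

The term $U=\emptyset$ is $c_NA_b^\dagger A_a$. The rest preserves the degree. By Cauchy–Schwarz and Lemma 3, its norm is at most

$$C\sum_{k\ge1}|\tilde\kappa|^kN^{1/4+k\delta}=O(N^{-1/4+\delta}).$$

Let $\beta$ be the squared norm of $A_a^\dagger$ on degrees at most $N^K$. It is finite, and it bounds the squared norm of $A_a$ on the same space. The case $a=b$ gives $\beta\le1+c_N\beta+o(1)$. Since $\mathfrak q_{aa}<1$, we get $\beta\le C$. We may now replace $c_N$ by its limit. ∎

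*Proof of (5).* The first commutator vanishes exactly. The second is $\delta_{ab}u_a^2\sum_I\Psi_I^{\mathsf L}\Psi_I^{\mathsf R}$. For $a=b$ it multiplies $\Psi_S$ by the average of $(-1)^{|I\cap S|}$ over $I$. Since $q_a$ is even, this average is unchanged when $S$ is replaced by its complement, so assume $|S|\le N/2$.

Choose $t=\min(|S|,\lfloor N^{3/4}\rfloor)$ disjoint pairs of sites, each with one site in $S$ and one outside. If $I$ contains exactly one site of some pair, exchanging the sites of the first such pair flips the sign, so these sets cancel. The sets containing a whole pair have probability at most $tp_a^2=O(N^{-1/4})$. The sets missing all pairs have probability

$$\prod_{i=0}^{q_a-1}\Big(1-\frac{2t}{N-i}\Big)=e^{-2tq_a/N}+o(1).$$

If $t=|S|$, these last sets all have sign $+1$. Otherwise both their probability and $e^{-2|S|q_a/N}$ are $o(1)$. In either case the average is $e^{-\Delta_a\ell}+o(1)$, uniformly in $S$. ∎

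*Proof of (6).* By boundedness and uniform approximation, we may take $F$ Lipschitz with compact support, and replace $\lambda\Delta_a$ by $\lambda'=2qq_a/N$. Both sides then vanish unless $S$ or its complement has at most $C\sqrt N$ elements. The two cases are symmetric, so take $|S|\le C\sqrt N$.

Split $A^\dagger=\sum_rA^\dagger_{(r)}$ according to $r=|I\cap S|$. The piece $A^\dagger_{(r)}$ changes the size by $q_a-2r$, so the error in (6) is

$$\sum_rA^\dagger_{(r)}\big[F(\ell+\lambda'-4qr/N)-F(\ell+\lambda')\big].$$

Each $A^\dagger_{(r)}$ is a Fourier coefficient of $e^{it\mathsf s}A^\dagger e^{-it\mathsf s}$ and so has norm at most $C$. The terms with $r\le\log N$ therefore contribute $O(N^{-1/2}\log^2N)$.

For larger $r$, use $\|\sum_I\partial_I^\dagger\xi_I\|^2\le(n+1)\sum_I\|\xi_I\|^2$, valid when the $\xi_I$ have degree at most $n$. It gives

$$\|A_{(r)}^\dagger\|^2\le(N^K+1)\max_{|S|\le C\sqrt N}\Pr\big(|I\cap S|=r\big)\le(N^K+1)\,C^r/r!\,.$$

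The sum of the square roots over $r>\log N$ tends to zero. ∎

## 3 Representations of the chord algebra

### 3.1 One side

A representation of (4) need not contain any state without chords. We show that such a representation behaves like a very long wormhole in $\mathcal F$. In this subsection $\mathfrak q_{ab}$ is any real symmetric matrix with $\mathfrak q_*<1$.

**Proposition 4.** *Let bounded operators $A_a$ on a Hilbert space $\mathcal K$ satisfy (4). Let $D_i$ be finitely many bounded operators commuting with all $A_a$ and $A_a^\dagger$. For any polynomials $f_i$,*

$$\Big\|\sum_if_i(A,A^\dagger)D_i\Big\|_{\mathcal K}\le\Big\|\sum_if_i(\alpha^{\mathsf L},\alpha^{\mathsf L\dagger})\otimes D_i\Big\|_{\mathcal F\otimes\mathcal K}.$$

*In particular, the Fock representation of the universal C\*-algebra of (4) is faithful.*

*Proof.* Call the two operators $Z$ and $\hat Z$. Define $\Phi_m:\mathcal K\to\mathcal F_m\otimes\mathcal K$ through its adjoint,

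$$\Phi_m^\dagger\big(|w\rangle\otimes\xi\big)=A_{w_1}^\dagger\cdots A_{w_m}^\dagger\xi,\qquad\Phi_{-1}=0 .$$

Thus $\Phi_m$ peels $m$ chords off a state.

Let $\mathcal K_0=\bigcap_a\ker A_a$. By (4), the maps $\Phi_m^\dagger$ embed $\mathcal F\otimes\mathcal K_0$ isometrically in $\mathcal K$. The image reduces all our operators, and $Z$ acts on it as $\hat Z$. Passing to the complement, we may assume $\mathcal K_0=0$.

Let $Q_a|w\rangle=\prod_j\mathfrak q_{aw_j}|w\rangle$. This operator is Hermitian and has norm at most $\mathfrak q_*^m$ on $\mathcal F_m$. Letting each operator act on its own tensor factor, we have

$$\Phi_mA_a=\alpha_a^{\mathsf L}\Phi_{m+1},\qquad A_a\Phi_m=\alpha_a^{\mathsf R}\Phi_{m+1},\tag{8}$$

$$\Phi_mA_a^\dagger=\alpha_a^{\mathsf L\dagger}\Phi_{m-1}+Q_aA_a^\dagger\Phi_m.\tag{9}$$

The adjoints of (8) add a letter at either end of $w$. The adjoint of (9) is the result of moving $A_a$ through $A_{w_1}^\dagger\cdots A_{w_m}^\dagger$, and has the form of the coproduct of [6]. From (3) and (8), uniformly in $m$,

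$$\|\Phi_{m+1}\xi\|\le C\|\Phi_m\xi\|,\qquad\|\Phi_mA_a\xi\|\le C\|\Phi_m\xi\|.\tag{10}$$

Set $\rho_m=\Phi_m^\dagger\Phi_m$, so that $\rho_0=1$ and $\rho_1=\sum_aA_a^\dagger A_a$.

*Step 1: $\rho_1$ is bounded below.* Define

$$\Theta_m|w\rangle=(-1)^m\prod_{i<j}\mathfrak q_{w_iw_j}\,|w_m\cdots w_1\rangle,\qquad\Pi=\sum_{m\ge0}\Phi_m^\dagger\Theta_m\Phi_m .$$

For one species this is the familiar vacuum projector of a $\mathfrak q$-boson [17]. The series converges in norm by (10), because $\|\Theta_m\|\le\mathfrak q_*^{m(m-1)/2}$.

Reversal exchanges left and right, and adding a letter $a$ multiplies $\prod_{i<j}\mathfrak q_{w_iw_j}$ by $Q_a$. Hence $\alpha_a^{\mathsf L}\Theta_{m+1}=-Q_a\Theta_m\alpha_a^{\mathsf R}$. By (8) and the adjoint of (9),

$$A_a\Pi=\sum_m\Phi_m^\dagger\big(\alpha_a^{\mathsf L}\Theta_{m+1}+Q_a\Theta_m\alpha_a^{\mathsf R}\big)\Phi_{m+1}=0 .$$

Since $\mathcal K_0=0$, this forces $\Pi=0$. The $m=0$ term of $\Pi$ is the identity, so

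$$\|\xi\|^2\le\sum_{m\ge1}\|\Theta_m\|\,\|\Phi_m\xi\|^2\le C\,\langle\xi,\rho_1\xi\rangle .$$

*Step 2: the $\rho_m$ are uniformly bounded above and below.* Applying (9) to $A_a\xi$ and using (8) and (10) gives

$$\langle\xi,\rho_m\rho_1\xi\rangle=\sum_a\langle A_a\xi,\rho_{m-1}A_a\xi\rangle+O(\mathfrak q_*^m)\,\langle\xi,\rho_m\xi\rangle .$$

Let $t_m^-$ and $t_m^+$ be the bottom and top of the spectrum of $\rho_m$. The sum on the right lies between $t_{m-1}^-\langle\xi,\rho_1\xi\rangle$ and $t_{m-1}^+\langle\xi,\rho_1\xi\rangle$. Take approximate eigenvectors of $\rho_m$ at $t_m^\pm$, and divide by $\langle\xi,\rho_1\xi\rangle$, which is bounded below by Step 1. We find

$$t_m^-(1+C\mathfrak q_*^m)\ge t_{m-1}^-,\qquad t_m^+(1-C\mathfrak q_*^m)\le t_{m-1}^+ .$$

As $\sum_m\mathfrak q_*^m<\infty$, there is a $C_0$ with $C_0^{-1}\le\rho_m\le C_0$ for all $m$.

*Step 3: averaging over lengths.* Let $\Phi=n^{-1/2}\bigoplus_{m=n+1}^{2n}\Phi_m$. Then $C_0^{-1}\le\Phi^\dagger\Phi\le C_0$. By (8) and (9), $\Phi$ intertwines $A_a,A_a^\dagger$ with $\alpha_a^{\mathsf L},\alpha_a^{\mathsf L\dagger}$ up to errors $O(n^{-1/2})$. These come from the two ends of the sum and from $Q_a$. It intertwines $D_i$ and $D_i^\dagger$ exactly. For fixed $k$, therefore,

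$$C_0^{-1/2}\|Z\|^{2k}\le\|\Phi(Z^\dagger Z)^k\|\le C_0^{1/2}\|\hat Z\|^{2k}+O_k(n^{-1/2}).$$

Let $n\to\infty$, take the $2k$-th root, and let $k\to\infty$. ∎

### 3.2 Two sides

A *representation* of the chord algebra consists of bounded operators $A_a^\sigma$ and a unital $*$-representation $F\mapsto F(\ell)$ of $C([0,\infty])$, satisfying (4)–(6).

The relations let us normal order any polynomial $Y$ in these generators. That is, $Y$ is a sum of terms with creation operators on the left, a function of $\ell$ in the middle, and annihilation operators on the right. Let $G_Y(\ell)$ be the term with no oscillators. It is continuous on $[0,\infty]$, and

$$G_Y(\lambda\Delta)=\langle *|Y|*\rangle_{\mathcal H_\Delta}.\tag{11}$$

**Proposition 5.** *In every representation of the chord algebra, every polynomial $Z$ in the generators satisfies $\|Z\|\le\|Z\|_{\rm bulk}$.*

*Proof.* Let $\mathcal K_0$ be the common kernel of all the $A_a^\sigma$, and let $\mathcal K_1$ be the closed invariant subspace it generates. For $\xi=\sum_iY_i\eta_i$ with $\eta_i\in\mathcal K_0$,

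$$\|Z\|_{\rm bulk}^2\|\xi\|^2-\|Z\xi\|^2=\sum_{ij}\langle\eta_i,G_{ij}(\ell)\eta_j\rangle,\qquad G_{ij}=G_{Y_i^\dagger(\|Z\|_{\rm bulk}^2-Z^\dagger Z)Y_j}.$$

By (11), the matrix $G_{ij}(x)$ is positive semidefinite at every $x\in[0,\infty]$. This proves the bound on $\mathcal K_1$.

The complement $\mathcal K_1^\perp$ is invariant and contains no common null vector of the $A_a^\sigma$. Suppose that the spectrum of $\ell$ on it has a finite minimum $\ell_0$. Choose $F$ with $F(\ell_0)=1$ and $F=0$ on $[\ell_0+\lambda\min_a\Delta_a,\infty]$. Then $F(\ell)\ne0$, while (6) gives

$$A_a^\sigma F(\ell)=F(\ell+\lambda\Delta_a)A_a^\sigma=0 .$$

This is a contradiction. So $\ell=\infty$ on $\mathcal K_1^\perp$, and by (5) all left operators commute there with all right operators.

Apply Proposition 4 to the left operators, with the right ones as coefficients, and then to the right operators. This bounds $Z$ by its norm on $\mathcal F\otimes\mathcal F\cong\mathcal H_\infty$. ∎

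## 4 From the boundary to the bulk

### 4.1 Proof of Theorem 1

*Upper bound.* An observable $Z$ acts on $\mathcal G$ by pointwise multiplication. Fix $K\ge2$ and $\varepsilon>0$. We claim that for large $N$,

$$\|Z\xi\|\le(\|Z\|_{\rm bulk}+\varepsilon)\|\xi\|\qquad\text{whenever }\deg\xi\le N^K.\tag{12}$$

Otherwise there are unit vectors $\xi_N$ violating (12) along a subsequence. Take a free ultrafilter on that subsequence, and set $\varphi(Y)=\lim\langle\xi_N,Y\xi_N\rangle$ for polynomials $Y$ in the generators. This is a positive functional.

Apply Proposition 2 with exponent $K+1$. It gives $\varphi(Y^\dagger g^\dagger gY)\le C\varphi(Y^\dagger Y)$ when $g$ is a generator. It gives $\varphi(Y^\dagger g^\dagger gY)=0$ when $g$ is the difference of the two sides of a relation. The GNS construction therefore yields a representation of the chord algebra with $\|Z\|\ge\|Z\|_{\rm bulk}+\varepsilon$, contradicting Proposition 5.

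Let $Z$ have degree at most $r\geq1$ in the $X_a^\sigma$, and put $k=\lfloor N^K/2r\rfloor$. Regard each $\Psi_S$ as a constant polynomial. Applying (12) repeatedly to $Z$ and $Z^\dagger$,

$$\mathbb E\|Z\|_{\mathcal H^{(N)}}^{2k}\le\sum_S\langle\Psi_S,(Z^\dagger Z)^k\Psi_S\rangle_{\mathcal G}\le2^N(\|Z\|_{\rm bulk}+\varepsilon)^{2k}.\tag{13}$$

By Markov's inequality, the norm exceeds $\|Z\|_{\rm bulk}+2\varepsilon$ with probability at most $e^{-N^K/C}$. Since $K$ and $\varepsilon$ are arbitrary, this is the stated tail bound. The Borel–Cantelli lemma gives the almost sure upper bound. Equation (13) also shows that each moment of $\|X_a\|$ is bounded in $N$.

*Lower bound.* Given $\Delta$, choose $S$ with $|S|=\lfloor\Delta q\rfloor$, or $|S|=N/2$ if $\Delta=\infty$. The constant polynomial $\Psi_S$ is annihilated by all the $A_a^\sigma$, and its length tends to $\lambda\Delta$. For an observable $Y$, put $f(J)=\langle\Psi_S,Y\Psi_S\rangle_{\mathcal H^{(N)}}$. Normal ordering with Proposition 2 gives $\mathbb Ef\to\langle*|Y|*\rangle_{\mathcal H_\Delta}$.

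To control the fluctuations, take unit vectors $(g_I)$ and $\chi\in\mathcal H^{(N)}$, and let $\xi=(\sum_Ig_I\partial_{a,I}^\dagger)^n\chi$. Then

$$\frac{\|A_a^\sigma\xi\|^2}{\|\xi\|^2}=n\,\Big\|u_a\sum_Ig_I\Psi_I^\sigma\chi\Big\|^2 .$$

The left side is at most $C$ for $n=N^2$. By duality, for all $\phi,\chi$,

$$u_a^2\sum_I|\langle\phi,\Psi_I^\sigma\chi\rangle|^2\le CN^{-2}\|\phi\|^2\|\chi\|^2.$$

The derivative $\partial_{a,I}f$ is a fixed number of terms $u_a\langle\phi,\Psi_I^\sigma\chi\rangle$, where $\phi,\chi$ do not depend on $I$ and their norms have bounded moments. The Gaussian Poincaré inequality gives $\operatorname{Var}f=O(N^{-2})$. By Chebyshev and Borel–Cantelli, almost surely

$$\langle\Psi_S,Y\Psi_S\rangle\to\langle*|Y|*\rangle_{\mathcal H_\Delta}.\tag{14}$$

Consequently $\liminf\|Z\|_{\mathcal H^{(N)}}\ge\|ZY|*\rangle\|/\|Y|*\rangle\|$ whenever $Y|*\rangle\neq0$. A product of the $X_a^\sigma$ acting on $|*\rangle$ creates the corresponding word plus shorter words, as in the reconstruction of [1]. So the vectors $Y|*\rangle$ are dense in $\mathcal H_\Delta$, and countably many choices of $(\Delta,Y)$ give the lower bound.

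Finally, apply both bounds to a countable dense family of observables. Since the $\|X_a\|$ are almost surely bounded, they hold for all observables at once. ∎

### 4.2 Every state is a chord state

**Corollary 6.** *The following hold almost surely.*

1. *The spectrum of any Hermitian observable on $\mathcal H^{(N)}$ converges in Hausdorff distance to the closure of the union of its spectra on the $\mathcal H_\Delta$.*
2. *Fix observables $Z_1,\dots,Z_r$ and $\varepsilon>0$. For large $N$ and for every density matrix on $\mathcal H^{(N)}$, there is a density matrix on $\bigoplus_\Delta\mathcal H_\Delta$ with the same expectation values of $Z_1,\dots,Z_r$ to within $\varepsilon$. The converse also holds.*
3. *The matrices $X_0,\dots,X_d$ converge strongly to the mixed $\mathfrak q$-Gaussian family $x_a=\alpha_a^{\mathsf L}+\alpha_a^{\mathsf L\dagger}$ on $\mathcal F$. That is, the normalized trace and the norm of every polynomial converge.*

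*Proof.* For 1, apply Theorem 1 to polynomials in $Z$, and hence to continuous functions of $Z$.

For 2, we may take the $Z_i$ Hermitian. The attainable vectors of expectation values form a convex set, with support function $t\mapsto\max\operatorname{spec}\sum_it_iZ_i$. These functions are uniformly Lipschitz, and by 1 they converge pointwise to the bulk support function. They therefore converge uniformly on the unit sphere, which is Hausdorff convergence of the closed convex sets.

For 3, Proposition 4 gives $\|Z\|_\Delta\le\|Z\|_0$ when $Z$ contains only left operators. The traces converge by (14) with $\Delta=0$. ∎

The state in part 2 may depend on the couplings in any way. It may be an energy eigenstate, or a state evolved for an exponentially long time. The simplest case of part 3 is $\|H\|\to2/\sqrt{1-e^{-\lambda}}$, the double scaled case of the edge theorem in [9].

### 4.3 The ground state of two coupled copies

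Up to normalization and an additive constant, the Maldacena–Qi Hamiltonian [18] is

$$H_\mu=H^{\mathsf L}+H^{\mathsf R}+\mu\,\frac{2q}N\,\mathsf s,\qquad\mu>0 .$$

The bulk-to-boundary map supplies trial states for $H_\mu$. Theorem 1 lets us show that no other state does better. Take $H$ to be the only species, put $\mathfrak q=e^{-\lambda}$, and let $T$ be the transfer matrix of the empty wormhole in the orthonormal chord basis:

$$T|n\rangle=\sqrt{\tfrac{1-\mathfrak q^{n+1}}{1-\mathfrak q}}\;|n+1\rangle+\sqrt{\tfrac{1-\mathfrak q^{n}}{1-\mathfrak q}}\;|n-1\rangle .$$

**Corollary 7.** *Almost surely, the lowest eigenvalue $E_N$ of $H_\mu$ converges to that of the tridiagonal matrix $2T+\mu\lambda n$.*

*Proof.* For a polynomial $f$, the state $f(H)\Omega$ has size at most $q\deg f$. On this state $2q\mathsf s/N$ agrees with $\min(\ell,\Lambda)$ for a large constant $\Lambda$. By (14), these trial states give $\limsup E_N\le\min\operatorname{spec}(2T+\mu\lambda n)$.

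For the other direction, let $F(x)=\mu\max(\Lambda-x,0)$. Then

$$H_\mu\ge H^{\mathsf L}+H^{\mathsf R}+\mu\Lambda-F(\ell).$$

On $\mathcal H_\Delta$, the parity of the chord number reverses the signs of $H^{\mathsf L}$ and $H^{\mathsf R}$. So the bottom of the spectrum of the right side is $\mu\Lambda+C-\|Z\|_\Delta$, where $Z=H^{\mathsf L}+H^{\mathsf R}+F(\ell)+C$ and $C>0$ is large enough to make $Z$ positive.

Let $Y$ be a product of creation operators. Normal ordering writes $\langle*|Y^\dagger Z^{2k}Y|*\rangle$ as a polynomial with nonnegative coefficients in $e^{-\lambda\Delta}$ and the numbers $F(\lambda\Delta+\lambda n)$. It is therefore largest at $\Delta=0$, and

$$\|Z^kY|*\rangle\|_{\mathcal H_\Delta}\le C_Y\|Z\|_0^k\qquad\text{for all }k.$$

The vectors $Y|*\rangle$ span a dense subspace, so the spectral theorem gives $\|Z\|_\Delta\le\|Z\|_0$. On $\mathcal H_0$ we have $H^{\mathsf L}=H^{\mathsf R}=T$. Corollary 6 now yields

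$$\liminf E_N\ge\min\operatorname{spec}\big(2T+\mu\min(\lambda n,\Lambda)\big).$$

As $\Lambda\to\infty$ the operator on the right converges to $2T+\mu\lambda n$ in the norm resolvent sense, because $T$ is bounded. ∎

## 5 Discussion

We end with the scope of the result and some open questions.

1. *Resolution*: completeness refers to fixed observables at fixed accuracy. Many orthogonal microscopic states have the same bulk description, and the extra chord records all that our observables can learn about the difference. The theorem says nothing about level spacings.

2. *One-sided black holes*: a product state has squared overlap at most $2^{-N/2}$ with each $\Psi_S$, and only $e^{o(N)}$ sets $S$ have length below a given bound. Its length therefore tends to infinity. Such states are not vectors in the Hilbert space of [1], but Corollary 6 shows that their correlators are limits of bulk correlators.

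3. *Rates*: the remainder in (4) is $O(N^{-1/4+\delta})$ when the finite $N$ crossing weight is used. The compactness argument of Section 4.1 gives no rate for the norms. A rate with explicit dependence on $\lambda$ would be needed to take the Schwarzian limit together with $N\to\infty$.

4. *Longer wormholes*: Proposition 2 reaches every power of $N$. We do not know the largest chord number at which it holds.

## Appendix A: An exclusion principle for chords

Here we prove Lemma 3. Fix a species and a side, and write $p=p_a$ and $\bar p=1-p$. Note that $Np^2$ has a finite positive limit.

**First quantization.** Let $V=(\mathbb C^2)^{\otimes N}$ be the space of functions of subsets $I$ of any size, and let $\nu(I)=p^{|I|}\bar p^{N-|I|}$. The functions $\sqrt\nu\,\chi_U$ form an orthonormal product basis of $V$. Call the factor at site $i$ $|1\rangle$ if $i\in U$ and $|0\rangle$ otherwise. In this basis, the state of an occupied site $i\in I$ is

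$$|e\rangle=\sqrt p\,|0\rangle+\sqrt{\bar p}\,|1\rangle .$$

Let $\mathsf n$ measure $|U|$, and let $P_k$ project onto $\mathsf n=k$. On $V\otimes V$, multiplication by $(-1)^{|I\cap I'|}$ is

$$\Sigma=\bigotimes_{i=1}^N\big(1-2|ee\rangle\langle ee|\big).$$

Let $\tau$ be $\Sigma$ times the swap of the two factors. The operators $\tau_{i,i+1}$ generate a unitary representation of the permutation group on $V^{\otimes m}$. Let $\mathcal S_m$ project onto its invariant vectors, and define

$$x_k=\max_{1\le m\le N^K}m\,\|P_k^{(1)}\mathcal S_m\|^2,$$

where the superscript names the tensor factor. We will show that

$$x_k\le CN^{k\delta}\quad\text{for all }k.\tag{15}$$

To see that this implies the lemma, it is enough to take $\xi$ of definite Hermite degree $m\ge1$ in the couplings of our species. Put

$$\phi(I_1,\dots,I_m)=(m!)^{-1/2}\,b_{I_m}\cdots b_{I_1}\xi,$$

extended by zero to sets of other sizes. Since $\sum_Ib_I^\dagger b_I$ is the degree, $\|\phi\|=\|\xi\|$. By (7), $\mathcal S_m\phi=\phi$. On sets of size $q_a$ we have $\nu(I)=\pi_a u_a^2$, where $\pi_a=\nu(|I|=q_a)\ge N^{-1/4}/C$ by Stirling's formula. Hence

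$$\pi_a\sum_{|U|=k}\|B_U\xi\|^2=m\|P_k^{(1)}\phi\|^2\le x_k\|\xi\|^2 .$$

**A recursion.** Let $\mathcal S'=1\otimes\mathcal S_{m-1}$. Sorting permutations by whether they fix the first factor gives

$$m\,\mathcal S_m=\mathcal S'\big(1+(m-1)\tau_{12}\big)\mathcal S' .$$

So $m\|P_j^{(1)}\mathcal S_m\|^2$ is the maximum of $1+(m-1)\langle v,\tau_{12}v\rangle$ over unit vectors with $v=P_j^{(1)}\mathcal S'v$. Such a vector is invariant in its last $m-1$ factors, so $(m-1)\|P_k^{(2)}v\|^2\le x_k$. Decomposing the second factor on both sides gives

$$x_j\le1+\sum_{k,l}\theta^j_{kl}\sqrt{x_kx_l},\qquad\theta^j_{kl}=\big\|(P_j\otimes P_k)\,\Sigma\,(P_l\otimes P_j)\big\|.\tag{16}$$

We need two facts about the coefficients.

**The difference $\mathsf n^{(1)}-\mathsf n^{(2)}$ is nearly conserved.** We claim that

$$\theta^j_{kl}\le C\,36^j\,(36p)^{|k+l-2j|/2}.\tag{17}$$

For $z=(36p)^{\pm1/2}$, consider

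$$\Sigma_z=(z/6)^{\mathsf n^{(1)}}z^{-\mathsf n^{(2)}}\;\Sigma\;z^{-\mathsf n^{(1)}}(z/6)^{\mathsf n^{(2)}} .$$

This is the $N$-th tensor power of a $4\times4$ matrix

$$\operatorname{diag}\big(1,\tfrac16,\tfrac16,\tfrac1{36}\big)-2|v_+\rangle\langle v_-| .$$

The $00$ component of each of $v_\pm$ is $p$. The other three components are at most $1/6$, because $\sqrt p\,z^{\pm1}\le1/6$ for $p\le1/36$.

Split the matrix into blocks along $|00\rangle$ and its complement. The corner entry is $1-2p^2$, the off-diagonal blocks have norm at most $p$, and the remaining block has norm at most $\frac16+\frac6{36}=\frac13$. Its norm is therefore at most

$$\left\|\begin{pmatrix}1&p\\p&1/3\end{pmatrix}\right\|\le1+\tfrac32p^2 .$$

Thus $\|\Sigma_z\|\le e^{3Np^2/2}\le C$. The block of $\Sigma$ in (16) appears in $\Sigma_z$ multiplied by $36^{-j}z^{2j-k-l}$. Choosing the better sign in $z$ gives (17).

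**A crossing has a finite chance of changing $\mathsf n$.** We claim that for each fixed $j$ there is a $\gamma_j>0$ with

$$\theta^j_{jj}\le1-\gamma_j.\tag{18}$$

Let $v$ be a unit vector in the range of $P_j\otimes P_j$, and let $W=\Sigma\,\mathsf n^{(1)}\Sigma-\mathsf n^{(1)}$. This is a sum over sites of

$$h=\big(\zeta|1\rangle\langle1|\zeta-|1\rangle\langle1|\big)\otimes|e\rangle\langle e|,\qquad\zeta=1-2|e\rangle\langle e| .$$

The first factor has diagonal entries $4p\bar p,\,-4p\bar p$ and norm $2\sqrt{p\bar p}$. The second has diagonal entries $p,\bar p$. Only the diagonal of $h$ preserves both $\mathsf n^{(1)}$ and $\mathsf n^{(2)}$, so

$$\langle v,Wv\rangle\ge4p\bar p\,(Np-2j).$$

The right side has a positive limit.

Next, $\langle00|h|00\rangle\le4p^2$, $\|h|00\rangle\|\le2p$ and $\|h\|\le1$. Call a site excited if it is not in the state $00$. The vector $v$ has at most $2j$ excited sites. Splitting $h$ into blocks as before,

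$$\|Wv\|\le4Np^2+2\cdot2p\sqrt{N(2j+1)}+2j\le C_j .$$

The middle term bounds the block that excites a site, and its adjoint. It follows from Cauchy–Schwarz, since each final set of excited sites is reached in at most $2j+1$ ways.

Finally, $Wv=\Sigma(\mathsf n^{(1)}-j)\Sigma v$ implies

$$\langle v,Wv\rangle\le\|(1-P_j^{(1)})\Sigma v\|\,\|Wv\| .$$

So $\|(1-P_j^{(1)})\Sigma v\|$ is bounded below. As $\Sigma$ is unitary, (18) follows.

**Solving the recursion.** Put $y=N^\delta$ and fix an integer $j_*\ge K/\delta$. For a constant $0<\eta<1$ to be chosen, let $w_k=\eta^{\min(k,2j_*)^2}$. Let $j$ maximize $x_k/(w_ky^k)$ over $0\le k\le N$. The $w_k$ lie between two positive constants, so (15) follows if $x_j\le Cy^j$.

If $j\ge j_*$, then $x_j\le N^K\le y^j$. If $j<j_*$, write $r=k+l-2j$. Maximality gives

$$\sqrt{x_kx_l}\le x_j\,\frac{\sqrt{w_kw_l}}{w_j}\,y^{r/2}.$$

We divide the sum in (16) into three parts.

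- The term $k=l=j$ is at most $(1-\gamma_j)x_j$ by (18).
- The other $2j$ terms with $r=0$ have $\sqrt{w_kw_l}/w_j=\eta^{(k-j)^2}\le\eta$. By (17) they sum to at most $2jC36^j\eta\,x_j$. Choose $\eta$ so that this is at most $\gamma_jx_j/3$ for every $j<j_*$.
- By (17), the terms with $r\ne0$ sum to at most $C_\eta\,x_j\sum_{r\ne0}(2j+|r|+1)(36py)^{|r|/2}$. Since $py\to0$, this is at most $\gamma_jx_j/3$ for large $N$.

Hence $x_j\le3/\gamma_j$. This proves (15) and Lemma 3. ∎
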